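\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\LL{\mathbf L}
\def\DD{\mathbf D}
\def\vv{\mathfrak v}
\def\gr{\mathrm{gr}}
\def\lct{\mathrm{lct}}
\def\ord{\mathrm{ord}}
\def\vol{\mathrm{vol}}
\def\ini{\mathrm{in}}
\def\Proj{\mathrm{Proj}\,}
\def\leq{\leqslant}
\def\geq{\geqslant}

\title{Optimal destabilizing vectors of Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ding invariant of a K-unstable Fano variety, divided by the $L^2$ norm, has a unique minimizer, and we describe it. It is the filtration of one quasi-monomial valuation, truncated at an explicit level. The graded ring of this valuation is finitely generated and defines a Fano variety with a torus action. This limit is semistable for a weight which may vanish on part of the moment polytope, and its semistability characterizes the valuation. The same holds for the $L^p$ norms, $1<p<\infty$. As a consequence, the infimum of the Ricci--Calabi energy of a Fano manifold is an algebraic number.
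\end{abstract}

\maketitle

\section{Introduction}

Kempf \cite{Kem} showed that an unstable vector in a representation of a reductive group has an essentially unique steepest destabilizing direction. Bruasse and Teleman \cite{BT} made this into a recipe for Harder--Narasimhan theorems: minimize the maximal weight on the unit sphere, flow in the minimizing direction, and obtain a semistable object of a new moduli problem. Bruasse \cite{Bru} carried it out in infinite dimension, for bundles and pairs on a curve. He first optimizes the eigenvalues of a fixed filtration. What remains is an extremal problem for a convex energy, which he solves by showing that this energy is monotone.

\

The K\"ahler--Einstein problem has the same formal structure. On a Fano manifold, the function $1-e^{h}$, where $h$ is the Ricci potential, is a moment map \cite{Don17}. Its squared norm is the \emph{Ricci--Calabi energy}. The directions are the test configurations and, more generally, the filtrations of the anticanonical ring. The maximal weight is the Ding invariant \cite{Ber}, and the norm is the $L^2$ norm used by Donaldson in \cite{Don05}.

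Hisamoto \cite{His} and Xia \cite{Xia} proved that the infimum of the normalized Ding invariant computes the infimum of the Ricci--Calabi energy, and Xia found a minimizer among finite energy geodesic rays. For toric varieties, Yao \cite{Yao} showed that the optimal convex function is the maximum of two affine functions. (For the parallel toric problem with the Donaldson--Futaki invariant, see \cite{Sze}, \cite{LSY}.)

Algebraic optimal degenerations of general Fano varieties are known for other functionals. One may replace the $L^2$ norm by the minimum norm \cite{BHLX}, \cite{LXZ}. One may also minimize the $H$-invariant of the K\"ahler--Ricci flow \cite{HL}, \cite{BLXZ}, or Wang's generalization of it \cite{Wan}, which uses a positive, strictly increasing, log-convex function in place of the exponential. \emph{For the $L^2$ norm itself, the algebraic nature of the optimal destabilizer is left open in \cite{His} and \cite{Xia}, and to our knowledge it has not been determined for general Fano varieties.}

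\

We solve this problem here for every K-unstable Fano variety $X$ with klt singularities. In the first part we prove that the optimal destabilizing vector exists, is unique, and has the form
$$\min(v,c),$$
where $v$ is a quasi-monomial valuation \emph{with finitely generated graded ring} and $c$ is a constant. Thus Yao's toric picture holds without any symmetry assumption. As in \cite{Bru}, the proof replaces the normalized weight by a convex energy. Here this energy becomes monotone only after truncation, which explains the shape of the answer.

In the second part we study the limit $X_0=\Proj\gr_vR$, where $R$ is the anticanonical ring. It is semistable for the weight $(c-v)_+$, and $(v,c)$ is the only pair with this property. This is the Harder--Narasimhan theorem attached to the Ding moment map. When the truncation is inactive, the optimal vector is a special test configuration, and it is optimal for the Donaldson--Futaki invariant too. A smooth threefold shows that truncation can occur, and that test configurations need not reach the infimum.

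The birational tools are borrowed. The use of bounded complements comes from Blum, Liu and Xu \cite{BLX}. The route to finite generation is due to Liu, Xu and Zhuang \cite{LXZ}, and its weighted form to \cite{BLXZ}. The comparison of $X$ with $X_0$ follows Li and Xu \cite{LX} and Han and Li \cite{HL}. The new points are the reduction to truncated valuations, and the proofs of properness and uniqueness for an integrand which is constant on a half-line.

\section{Fano varieties}\label{sec1}

Let $X$ be a Fano variety of dimension $n$, that is, a complex projective klt variety with $L=-K_X$ ample. Put
$$R=R(X)=\bigoplus_m R_m,\qquad R_m=H^0(X,mL),\qquad N_m=\dim R_m .$$
Here $m$ runs over the multiples of an integer $r$ such that $rL$ is very ample and $R_r$ generates $R$. We may replace $r$ by a multiple at any time. A general reference for what follows is \cite{Xu}.

A \emph{filtration} $\chi$ assigns a real number $\chi(s)$ to each nonzero $s\in R_m$. With $\chi(0)=\infty$, the sets $\{\chi\geq t\}\subset R_m$ are required to be linear subspaces, and
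$$\chi(ss')\geq\chi(s)+\chi(s'),\qquad |\chi(s)|\leq Cm .$$
The filtrations $\chi+b$ and $\min(\chi,c)$ take the values $\chi(s)+bm$ and $\min(\chi(s),cm)$.

A basis $(s_i)$ of $R_m$ is \emph{orthogonal} for $\chi$ if each $\{\chi\geq t\}$ is spanned by a part of it. Two filtrations $\chi,\chi'$ always have a common orthogonal basis, and the list of pairs $(\chi(s_i),\chi'(s_i))$ does not depend on it. They are \emph{equivalent} if $\sum_i|\chi(s_i)-\chi'(s_i)|=o(mN_m)$.

The measures $N_m^{-1}\sum_i\delta_{\chi(s_i)/m}$ converge to a probability measure $\nu_\chi$ \cite{BC}, whose mean we denote by $S(\chi)$. If $\chi\leq\chi'$, then $\nu_{\chi'}$ stochastically dominates $\nu_\chi$. So for a nonincreasing function $f$ which is $C$-Lipschitz on an interval containing both supports,
\begin{equation}\label{mono}
0\leq\int f\,d\nu_\chi-\int f\,d\nu_{\chi'}\leq C\,(S(\chi')-S(\chi)).
\end{equation}

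Ample test configurations correspond to finitely generated filtrations with integer values. Let $\chi^{(m)}$ be the smallest filtration of $\bigoplus_kR_{km}$ equal to $\lfloor\chi\rfloor$ on $R_m$. It is a test configuration and $\chi^{(m)}\leq\chi$. As $m$ becomes more divisible, $\nu_{\chi^{(m)}}\to\nu_\chi$, with uniformly bounded supports (\cite{BC}, \cite[Ch.~3]{Xu}).

By a \emph{valuation} we mean a real valuation $v$ of $\C(X)$, trivial on $\C$, whose log discrepancy $A(v)$ is finite. It defines a filtration $s\mapsto v(s)$, again denoted by $v$. By \cite{BJ}, there is a constant $0<\alpha\leq1$ such that for all $v$
\begin{equation}\label{alpha}
T(v):=\sup_{m,\ 0\neq s\in R_m}v(s)/m\ \leq\ A(v)/\alpha .
\end{equation}
The number $T(v)$ is the maximum of the support of $\nu_v$.

A \emph{complement} of a pair $(Z,B)$ is an effective $\Q$-divisor $\Gamma\sim_\Q-K_Z-B$ such that $(Z,B+\Gamma)$ is log canonical. A valuation $v$ is an \emph{lc place} of a complement $\Gamma$ of $X$ if $v(\Gamma)=A(v)$.

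\

Let $I^{t}_m$ be the base ideal of $\{\chi\geq mt\}\subset R_m$. The maximal weight is the \emph{Ding invariant}
$$\DD(\chi)=\LL(\chi)-S(\chi),\qquad \LL(\chi)=\sup\Big\{t\ \Big|\ \sup_m\, m\,\lct(X;I^t_m)\geq1\Big\}.$$
For a test configuration this is Berman's invariant of the normalization (\cite{XZ}, \cite[\S3]{BLXZ}). It is at most the Donaldson--Futaki invariant, with equality for special test configurations \cite{Ber}. The definition shows that $\LL$ is nondecreasing, that $\LL(t\chi+b)=t\LL(\chi)+b$ for $t>0$, and that $\LL(v)\leq A(v)$.

\

\emph{{\bf Stability criterion} (\cite{Fuj}, \cite{XZ}){\bf :} $X$ is K-semistable if and only if $\DD(\chi)\geq0$ for every filtration $\chi$.}

\

Fix $1<p<\infty$, with conjugate exponent $p'$, and put
$$\|\chi\|=\min_{t\in\R}\Big(\int|x-t|^p\,d\nu_\chi\Big)^{1/p},\qquad M(X)=\inf_{\|\chi\|\neq0}\frac{\DD(\chi)}{\|\chi\|}.$$
For $p=2$ this is the usual $L^2$ norm. The approximations $\chi^{(m)}$ show that $M(X)$ is also the infimum over test configurations. If $X$ is K-unstable, a filtration reaching $M(X)$ is an \emph{optimal destabilizing vector}.

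Consider the functions
$$\Phi(x)=\frac{|x|^p}{p}-x,\qquad \Psi(x)=\Phi(\min(x,1)),\qquad W=-\Psi' .$$
The function $\Phi$ is strictly convex with its minimum at $1$. Hence $\Psi$ is convex, nonincreasing and $C^1$, and $-1\leq\Psi\leq\Phi$. The function $W$ is positive on $(-\infty,1)$ and zero on $[1,\infty)$. We use three energies:
\begin{gather*}
Q(\chi)=\LL(\chi)+\int\Phi\,d\nu_\chi,\qquad Q^\flat(\chi)=\LL(\chi)+\int\Psi\,d\nu_\chi,\\
q(v,b)=A(v)+b+\int\Psi(x+b)\,d\nu_v(x).
\end{gather*}
They satisfy
\begin{equation}\label{chain}
Q(\min(\chi,1))\leq Q^\flat(\chi)\leq Q(\chi),\qquad Q^\flat(v+b)\leq q(v,b).
\end{equation}
Thus $Q$ and $Q^\flat$ have the same infimum, which we call $Q_X$. Since $Q(\chi)=\DD(\chi)+\frac1p\int|x|^pd\nu_\chi$, we have, whenever $\DD(\chi)<0$,
\begin{equation}\label{legendre}
\inf_{t>0,\ b\in\R}Q(t\chi+b)=-\frac1{p'}\Big(\frac{-\DD(\chi)}{\|\chi\|}\Big)^{p'} .
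\end{equation}
Once $Q_X$ is known to be finite, it follows that the optimal destabilizing vectors are the minimizers of $Q$, up to scaling and translation. We call $(v,b)$ an \emph{optimal pair} if $v$ is a nontrivial quasi-monomial valuation and $q(v,b)=Q_X$.

\begin{proposition}\label{exist}
Let $X$ be K-unstable. Then $-\infty<Q_X<0$ and there is an optimal pair $(v,b)$. The filtration $\min(v+b,1)$ is an optimal destabilizing vector.
\end{proposition}

\begin{proof}
We have $Q_X<0$ by (\ref{legendre}). We begin by dominating a filtration by a valuation.

\begin{lemma}\label{domin}
For any $\chi$ and $m$ there is a pair $(v,b)$ with $\chi^{(m)}\leq v+b$ and $A(v)+b\leq\LL(\chi)$, such that $v$ is trivial or is a divisorial lc place of a complement.
\end{lemma}

\begin{proof}
Let $(s_i)$ be an orthogonal basis of $R_m$ and $\lambda_i=\lfloor\chi(s_i)\rfloor/m$. For a valuation $u$ put $b(u)=\max_i(\lambda_i-u(s_i)/m)$. Then $\chi^{(m)}\leq u+b(u)$.

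Take a log resolution of $X$ and of all the divisors $\mathrm{div}(s_i)$. The retraction onto its monomial valuations does not increase $A$ and preserves each $u(s_i)$. On the monomial valuations, $A(u)+b(u)$ is a proper, bounded below, rational piecewise affine function. So its infimum $t$ over all valuations is rational, and is reached at a valuation $v$ which is trivial or divisorial. Put $b=b(v)$.

For any $u$ and all $k\geq0$ we have $kA(u)+b(ku)\geq t$. By the minimax theorem, there is a probability vector $\theta$ with
$$\sum\theta_i\lambda_i\geq t,\qquad \sum\theta_iu(s_i)\leq mA(u).$$
The first inequality cuts out a rational polytope which does not depend on $u$, and we may take for $\theta$ one of its vertices. Let $d$ be a common denominator of the vertices, and let $V\subset R_{md}$ be spanned by the corresponding monomials $\prod s_i^{d\theta_i}$. The base ideal $I$ of $V$ satisfies $u(I)\leq mdA(u)$ for all $u$, so $md\,\lct(X;I)\geq1$.

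Since $\chi\geq mdt$ on $V$, we get $\LL(\chi)\geq t=A(v)+b$. By Bertini's theorem, $\Gamma=\frac1{md}\mathrm{div}(s)$ is a complement for general $s\in V$. Finally $v(\Gamma)\geq t-b=A(v)$.
\end{proof}

By (\ref{mono}), this pair satisfies $q(v,b)\leq\LL(\chi)+\int\Psi\,d\nu_{\chi^{(m)}}$, and the right side tends to $Q^\flat(\chi)$. For the trivial valuation, $q=b+\Psi(b)\geq0$. Hence there is a sequence $(v_j,b_j)$ with $q(v_j,b_j)\to Q_X$ in which each $v_j$ is a divisorial lc place of a complement. The next lemma is the argument of \cite[\S4]{BLX}.

\begin{lemma}\label{finite}
There are finitely many cones of monomial valuations, on log resolutions of $X$, with the following property. For each divisorial lc place $v$ of a complement, one of the cones contains a valuation $v'$ with $A(v')=A(v)$ and $\nu_{v'}=\nu_v$.
\end{lemma}

\begin{proof}
By \cite[Theorem 3.5]{BLX}, which rests on \cite{Bir}, there is an integer $N$ such that every such $v$ is an lc place of a complement in $\frac1N|NL|$. These complements form a bounded family. By noetherian induction, they are covered by finitely many families $(\Gamma_y)_{y\in U}$ of the following kind: $U$ is smooth and connected, and there is a simultaneous log resolution $\pi_y:Y_y\to X$ of the pairs $(X,\Gamma_y)$ whose strata are smooth over $U$ with irreducible fibres. Fix a point $y'$ in each $U$, and take the cones of $Y_{y'}$.

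An lc place of $\Gamma_y$ is monomial on $Y_y$. After blowing up strata in the family, we may assume that $v$ is a multiple of $\ord_{F_y}$ for a boundary component $F$. The number $A_F=A(\ord_{F_y})$ does not depend on $y$. The measure of $\ord_{F_y}$ is determined by the volumes $\vol(\pi_y^*L-tF_y)$ for rational $t>0$, so it remains to see that these do not depend on $y$.

Choose rational numbers $\varepsilon,\eta>0$ with $\varepsilon A_F<\frac12$ and $\eta t<\frac12$. Write
$$K_{Y_y}+B^+_y-B^-_y=\pi_y^*(K_X+(1-\varepsilon)\Gamma_y),$$
with $B_y^\pm$ effective and without common components. Then $B_y^-$ is exceptional, and $F_y$ has coefficient $1-\varepsilon A_F>\eta t$ in $B_y^+$. For a general effective $H\sim_\Q(\varepsilon+\eta)L$ with small coefficients,
$$K_{Y_y}+B_y^+-\eta tF_y+\pi_y^*H\ \sim_\Q\ \eta(\pi_y^*L-tF_y)+B_y^- .$$
The right side has volume $\eta^n\vol(\pi_y^*L-tF_y)$. On the left we have a family of klt pairs, with simple normal crossings over an open subset of $U$ containing any two prescribed points. The volume of the log canonical divisor is constant in such a family \cite[Theorem 1.8]{HMX}.
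\end{proof}

We may therefore assume that all the $v_j$ lie in one cone.

\begin{lemma}
The numbers $A(v)$ and $b$ are bounded on the set $\{q\leq0\}$.
\end{lemma}

\begin{proof}
Choose $s_0\in R_r$ with $v(s_0)=0$, and put $\varepsilon=\alpha/2$. If $m'\leq\varepsilon m$, then by (\ref{alpha}) every nonzero element $s$ of $s_0^{(m-m')/r}R_{m'}\subset R_m$ has $v(s)\leq mA(v)/2$. So $\{v>mA(v)/2\}$ has codimension at least $N_{m'}$ in $R_m$. In the limit,
$$\nu_v\big([0,A(v)/2]\big)\geq\varepsilon^n .$$
Suppose $q(v,b)\leq0$. As $\Psi\geq-1$, we have $A(v)+b\leq1$, and hence $A(v)/2+b\leq(1+b)/2$. If $b\leq-1$, it follows that
$$0\geq b-1+\varepsilon^n\,\Psi\big((1+b)/2\big).$$
Since $\Psi$ is superlinear at $-\infty$, this bounds $b$ from below. We conclude with $0\leq A(v)\leq1-b$.
\end{proof}

The function $A$ is linear on the cone and positive away from its vertex, so a subsequence of $(v_j,b_j)$ converges to a pair $(v,b)$. The function $S$ is continuous on the cone \cite[Proposition 2.4]{BLX}. Applying (\ref{mono}) to two weight vectors and to their coordinatewise maximum, we see that $q$ is continuous too. Hence $q(v,b)=Q_X$, and $v$ is nontrivial because $Q_X<0$. The last assertion follows from (\ref{chain}).
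\end{proof}

We can now describe all the optimal vectors.

\begin{theorem}\label{main}
Let $X$ be a K-unstable Fano variety.
\begin{enumerate}
\item The optimal pair $(v,b)$ is unique, hence invariant under $\mathrm{Aut}(X)$. Up to scaling and translation, every optimal destabilizing vector is equivalent to
$$\chi_{op}=\min(v+b,1).$$
\item The ring $\gr_vR$ is finitely generated, and $X_0=\Proj\gr_vR$ is klt.
\end{enumerate}
\end{theorem}

\begin{proof}
For the moment, let $v$ be any nontrivial quasi-monomial valuation and $b$ any real number. As in \cite{HL} and \cite{BLXZ}, we use an Okounkov body on which $v$ is linear.

Choose a log resolution $\pi:Y\to X$ and a divisor $E=E_1+\dots+E_\rho$, having simple normal crossings with the exceptional locus, such that $v=v_\beta$ is monomial along a component of $\bigcap E_i$. We can arrange that the weights $\beta_1,\dots,\beta_\rho>0$ are linearly independent over $\Q$. At a general point of this component, take coordinates $z_1,\dots,z_n$ with $E_i=\{z_i=0\}$ for $i\leq\rho$. Order the exponents $\gamma\in\Z^n_{\geq0}$ first by $\ell(\gamma)=\sum_{i\leq\rho}\beta_i\gamma_i$ and then lexicographically. Let $\vv(s)$ be the least exponent in the Taylor series of $\pi^*s$. Then $v(s)=\ell(\vv(s))$.

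We recall the following facts (\cite{BC}, \cite{Bou}). The set $\Sigma_m=\vv(R_m\setminus0)$ has $N_m$ elements. The sets $\Sigma_m/m$ lie in a convex body $\Delta\subset\R^n$ and equidistribute for its Lebesgue probability measure $dx$. Given a filtration $\chi$, choose for each $\gamma\in\Sigma_m$ a section $s_\gamma$ with $\vv(s_\gamma)=\gamma$ and $\chi(s_\gamma)$ maximal. These sections form an orthogonal basis for both $\chi$ and $v$. Let $G_\chi$ be the least upper semicontinuous concave function on $\Delta$ with
\begin{equation}\label{transform}
\chi(s)\leq m\,G_\chi(\vv(s)/m)\qquad\text{for all $m$ and }0\neq s\in R_m .
\end{equation}
Then $G_\chi$ is bounded and pushes $dx$ forward to $\nu_\chi$.

The averages of $\chi(s_\gamma)/m$ and of $G_\chi(\gamma/m)$ both tend to $S(\chi)$. So (\ref{transform}) gives
\begin{equation}\label{gap}
\frac1{N_m}\sum_{\gamma\in\Sigma_m}\big|G_\chi(\gamma/m)-\chi(s_\gamma)/m\big|\longrightarrow0 .
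\end{equation}
Put $w=W(\ell+b)$, a continuous nonnegative function on $\Delta$. For bases $(s_i)$ orthogonal for $v$ and $\chi$, we obtain
\begin{equation}\label{weighted}
\lim_{m\to\infty}\frac1{N_m}\sum_iW\Big(\frac{v(s_i)}m+b\Big)\frac{\chi(s_i)}m=\int_\Delta wG_\chi\,dx .
\end{equation}

\begin{lemma}\label{crit}
The pair $(v,b)$ is optimal if and only if
$$\int_\Delta w\,dx=1,\quad\int_\Delta w\ell\,dx=A(v),\quad\LL(\chi)\geq\int_\Delta wG_\chi\,dx\ \text{ for all }\chi.\eqno(\star)$$
In that case, every minimizer $\chi$ of $Q$ has $G_\chi=\min(\ell+b,1)$ on the interior of $\Delta$.
\end{lemma}

\begin{proof}
Let $(v,b)$ be optimal. The two equalities say that the derivatives of $q(tv,b)$ in $b$ and in $t$ vanish at $t=1$.

Given $\chi$, let $\chi_t$ be the geodesic from $v+b$ to $\chi$. This is the filtration for which the $s_\gamma$ are orthogonal, with values $(1-t)(v(s_\gamma)+bm)+t\chi(s_\gamma)$. By \cite[\S3]{BLXZ}, it is indeed a filtration for $0\leq t\leq1$, and $\LL(\chi_t)\leq(1-t)\LL(\chi_0)+t\LL(\chi_1)$. With (\ref{gap}) we find
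$$Q_X\leq Q^\flat(\chi_t)\leq(1-t)(A(v)+b)+t\LL(\chi)+\int_\Delta\Psi\big((1-t)(\ell+b)+tG_\chi\big)dx .$$
The right side equals $Q_X$ at $t=0$, so its derivative there is nonnegative. By the two equalities, this derivative is $\LL(\chi)-\int wG_\chi\,dx$.

Conversely, assume $(\star)$ and put $G=\min(\ell+b,1)$. At each point of $\Delta$ we have $\Phi'(G)=-w$, so $G$ is the unique minimizer of $y\mapsto wy+\Phi(y)$. This holds also at the points where $w=0$. Since $wG=w(\ell+b)$, we get for every $\chi$
$$Q(\chi)\geq\int_\Delta\big(wG_\chi+\Phi(G_\chi)\big)dx\geq\int_\Delta\big(wG+\Phi(G)\big)dx=q(v,b).$$
So $(v,b)$ is optimal. Equality forces $G_\chi=G$ almost everywhere, hence on the interior by continuity.
\end{proof}

From now on $(v,b)$ is an optimal pair. Note that $b<1$, because $w\not\equiv0$. Let $\chi$ be a minimizer of $Q$. By Lemma \ref{crit} and (\ref{gap}), $\chi$ is equivalent to $\chi_{op}$. By concavity, $G_\chi\leq\min(\ell+b,1)$ on the boundary of $\Delta$ as well, so (\ref{transform}) gives $\chi\leq\chi_{op}$.

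If $(v',b')$ is a second optimal pair, we can apply this in both directions, and $\min(v+b,1)=\min(v'+b',1)$. Take $s_0\in R_r$ with $v(s_0)=v'(s_0)=0$. Evaluation at $s_0$ gives $b=b'$. Evaluation at $ss_0^k$ for large $k$ then gives $v(s)=v'(s)$. This proves (1).

\

For (2) we use two results of Liu, Xu and Zhuang.

\begin{proposition}[{\cite[Lemma 3.2 and Theorem 4.2]{LXZ}}]\label{lxz}\
\begin{enumerate}
\item[(a)] Let $Z$ be $\Q$-factorial and of Fano type, and let $B,F$ be effective $\Q$-divisors. There is $0<\varepsilon_0<1$, depending only on $\dim Z$ and on the coefficients of $B$ and $F$, such that if $(Z,B+(1-\varepsilon_0)F)$ has a complement, then so does $(Z,B+F)$.
\item[(b)] Let $v$ be monomial on $(Y,E)$ and an lc place of a complement $\Gamma$ of $X$. Assume that $\pi_*^{-1}\Gamma$ dominates an effective ample $\Q$-divisor containing no stratum of $E$. Then $\gr_vR$ is finitely generated and $\Proj\gr_vR$ is klt.
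\end{enumerate}
\end{proposition}

Take a general very ample divisor on $Y$, and a section $0\neq f\in R_{m_0}$ vanishing on its image in $X$. Put $D=\mathrm{div}(f)$. By (b), it suffices to find $\sigma>0$ and a complement $\Gamma\geq\sigma D$ having $v$ as an lc place. We first do this approximately.

\begin{lemma}\label{approx}
There are a rational number $\sigma>0$ and, for large $m$, complements $\Theta_m\geq\sigma D$ such that $(X,\Theta_m)$ is klt and $v(\Theta_m)\to A(v)$.
\end{lemma}

\begin{proof}
Let $\chi(s)$ be the largest $k$ such that $f^k$ divides $s$. This is a filtration. The concave function $G_\chi$ is nonnegative, and it is positive at $\vv(f)/m_0$. So it is positive on the whole interior of $\Delta$. Hence $\int wG_\chi\,dx>0$, although $w$ may vanish on an open set. Choose a rational $\sigma$ with $0<\sigma<\int wG_\chi\,dx$.

Let $(s_\gamma)$ be the basis of $R_m$ attached to $\chi$. Since $\int w\,dx=1$, there are rational probability vectors $(\theta_\gamma)_{\gamma\in\Sigma_m}$ with $\sum_\gamma|\theta_\gamma-w(\gamma/m)/N_m|\to0$. Put
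$$B_m=\frac1m\sum_\gamma\theta_\gamma\,\mathrm{div}(s_\gamma)\ \sim_\Q L .$$
By $(\star)$, $v(B_m)\to A(v)$. By (\ref{weighted}), $B_m\geq\sigma_mD$ with $\sigma_m\to\int wG_\chi\,dx$.

The concave functions $G:\Delta\to[0,1]$ are equicontinuous on compact subsets of the interior, and $\partial\Delta$ has measure zero. So there are $\varepsilon_m\to0$ with $\sum\theta_\gamma G(\gamma/m)\leq\int wG\,dx+\varepsilon_m$ for all such $G$. For any valuation $u$ we have $0\leq G_u\leq T(u)$. Therefore (\ref{transform}), $(\star)$ and (\ref{alpha}) give
$$u(B_m)\leq\sum_\gamma\theta_\gamma G_u(\gamma/m)\leq\LL(u)+\varepsilon_mT(u)\leq(1+\varepsilon_m/\alpha)A(u).$$
Thus $(X,\delta_mB_m)$ is klt for some rational numbers $\delta_m<1$ tending to $1$. We take $\Theta_m=\delta_mB_m+(1-\delta_m)H_m$, where $H_m\sim_\Q L$ is general.
\end{proof}

Let $\varepsilon_0$ be given by (a) for the dimension $n$, the coefficients of $\sigma D$ and the coefficient $1$. For a complement $\Gamma$, consider the function
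$$a_\Gamma(e)=A(v_e)-v_e(\Gamma),\qquad e\in\R_{\geq0}^\rho .$$
It is convex and homogeneous, and $0\leq a_\Gamma(e)\leq A(v_e)$.

By Kronecker's theorem, the ray $-\R_{>0}\beta$ is dense in $\R^\rho/\Z^\rho$. So there are integer vectors $\beta^{j}=t_j\beta+e^j$, $1\leq j\leq\rho$, with $t_j>0$ and with $e^j\in\R^\rho_{>0}$ close to a small multiple of the $j$-th basis vector. We can ensure that $A(v_{e^j})<\varepsilon_0/2$ and that $\beta$ is a positive combination of the $e^j$. Then $\beta$ is also a positive combination of the $\beta^j$. By Lemma \ref{approx}, for $m$ large,
$$a_{\Theta_m}(\beta^j)\leq t_j\,a_{\Theta_m}(\beta)+A(v_{e^j})<\varepsilon_0 .$$
Each $v_{\beta^j}$ is a positive integer multiple of some $\ord_{F_j}$. So the divisors $F_j$ have log discrepancy less than $\varepsilon_0$ for $(X,\Theta_m)$.

By \cite[Corollary 1.4.3]{BCHM}, there is a projective birational morphism $Z\to X$, with $Z$ being $\Q$-factorial, which extracts exactly those $F_j$ that are exceptional. Let $(Z,\Theta_Z)$ be the crepant pullback of $(X,\Theta_m)$. It is klt and $K_Z+\Theta_Z\sim_\Q0$. The divisor $\Theta_Z$ is effective, and it is big because its support contains that of the pullback of $\Theta_m$. So $Z$ is of Fano type.

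Let $F$ be the reduced sum of the $F_j$, and let $B$ be the strict transform of $\sigma D$ with the components of $F$ removed. Then $B+(1-\varepsilon_0)F\leq\Theta_Z$. By (a), the pair $(Z,B+F)$ has a complement $\Gamma_Z$. The image $\Gamma$ of $B+F+\Gamma_Z$ is a complement of $X$, with $\Gamma\geq\sigma D$ and $a_\Gamma(\beta^j)=0$ for all $j$. By convexity $a_\Gamma(\beta)=0$, that is, $v$ is an lc place of $\Gamma$. This proves (2).
\end{proof}

Thus, whether or not $\chi_{op}$ is finitely generated, it determines an algebraic limit $X_0$. We now identify the moduli problem for which $X_0$ is semistable.

\section{Fano varieties with a vector field}

Consider pairs $(Y,\xi)$, where $Y$ is a Fano variety and $\xi$ is a real cocharacter of a torus acting on $Y$. The action lifts canonically to $R(Y)$, so $\xi$ defines a real grading of $R(Y)$. Let $\chi_\xi(s)$ be the lowest degree occurring in $s$, and let $\T\subset\mathrm{Aut}(Y)$ be the smallest torus which has $\xi$ as a real cocharacter.

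Let $a\in\R$. We say that $(Y,\xi)$ is \emph{$a$-semistable} if every $\T$-invariant filtration $\chi$ of $R(Y)$ satisfies
$$\LL(\chi)\geq\lim_{m\to\infty}\frac1{N_m}\sum_iW\Big(\frac{\chi_\xi(s_i)}m+a\Big)\frac{\chi(s_i)}m ,$$
where $(s_i)$ is an orthogonal basis of eigenvectors. This is weighted Ding semistability, for a weight which is allowed to vanish. For $p=2$ the weight is the function $(1-a-\langle x,\xi\rangle)_+$ on the moment polytope. For $\xi=0$ and $a=0$ we recover K-semistability.

A filtration $\chi$ of $R$ is \emph{special} if $\gr_\chi R\simeq R(Y)$ in sufficiently divisible degrees, for some Fano variety $Y$. Its grading is then that of $\chi_\xi+a$, for a cocharacter $\xi$ and a real number $a$. A nontrivial quasi-monomial valuation is \emph{special} if it satisfies the conclusion of Theorem \ref{main}(2). We need the following standard facts.

\begin{proposition}[{\cite[\S2]{LX}, \cite[\S\S2--3]{HL}}]\label{special}\
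\begin{enumerate}
\item One has $\LL(\chi_\xi)=0$. If $\chi$ is special with grading $\chi_\xi+a$, then $\LL(\chi)=a$.
\item A special valuation $v$ is a special filtration, with limit $(X_0,\xi)$ say. The grading of $\gr_vR$ defines a quasi-monomial valuation $v_0$ on $X_0$, with $v_0=\chi_\xi+A(v)$ and $A(v_0)=A(v)$.
\end{enumerate}
\end{proposition}

Here is the Harder--Narasimhan theorem for our problem.

\begin{theorem}\label{hn}
Let $X$ be a K-unstable Fano variety. There is exactly one pair $(v,b)$, with $v$ a special valuation, whose limit $(X_0,\xi)$ is $(A(v)+b)$-semistable. It is the optimal pair of $X$. Moreover, $(v_0,b)$ is the optimal pair of $X_0$, and $M(X_0)=M(X)$.
\end{theorem}

\begin{proof}
Let $(v,b)$ be the optimal pair, and put $\chi=v+b$. By Theorem \ref{main}, $v$ is special. Since $\nu_{v_0}=\nu_v$, we have
$$Q_{X_0}\leq q(v_0,b)=Q_X<0 .$$
So $X_0$ is K-unstable, and Theorem \ref{main} applies to it. Let $(v',b')$ be its optimal pair and $\chi'=v'+b'$. This filtration is special and $\T$-invariant. Hence $\gr_{\chi'}\gr_\chi R=R(X_1)$ for a Fano variety $X_1$, and this ring carries two compatible real gradings, coming from $\chi$ and from $\chi'$.

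\begin{lemma}
For small $\varepsilon>0$ there is a filtration $\chi_\varepsilon$ of $R$ with
$$Q^\flat(\chi_\varepsilon)\leq(1-\varepsilon)Q_X+\varepsilon Q_{X_0}.$$
\end{lemma}

\begin{proof}
Choose generators of $R(X_1)$ which are homogeneous for $m$ and for the two gradings, and let $\lambda,\lambda'$ be the two vectors of weights. Lift them to $\T$-eigenvectors of $\gr_\chi R$, and then to $R$. We obtain a presentation $R=\C[x]/I$ in which $\chi$ is the quotient of the filtration with weights $\lambda$, and
$$\gr_\chi R=\C[x]/\ini_\lambda I,\qquad R(X_1)=\C[x]/\ini_{\lambda'}\ini_\lambda I .$$
Let $\chi_\varepsilon$ be the quotient filtration for the weights $(1-\varepsilon)\lambda+\varepsilon\lambda'$. For small $\varepsilon>0$, the initial ideal of $I$ for these weights is $\ini_{\lambda'}\ini_\lambda I$ \cite[Proposition 1.13]{Stu}. So $\chi_\varepsilon$ is special with limit $X_1$, and its grading is the corresponding convex combination of the two gradings.

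Write these gradings as $\chi_\zeta+a_1$ and $\chi_{\zeta'}+a_2$. By Proposition \ref{special}, $a_2=\LL(\chi')$ and $\LL(\chi_\varepsilon)=(1-\varepsilon)a_1+\varepsilon a_2$. Since $|\chi_\varepsilon-\chi|\leq C\varepsilon m$ on $R_m$, letting $\varepsilon\to0$ gives $a_1=\LL(\chi)$. Finally, the convexity of $\Psi$, applied in a homogeneous basis of $R(X_1)$, gives
$$\int\Psi\,d\nu_{\chi_\varepsilon}\leq(1-\varepsilon)\int\Psi\,d\nu_\chi+\varepsilon\int\Psi\,d\nu_{\chi'} .$$
The lemma follows from (\ref{chain}).
\end{proof}

As $Q_X\leq Q^\flat(\chi_\varepsilon)$, we get $Q_X\leq Q_{X_0}$. So $Q_{X_0}=Q_X$, the pair $(v_0,b)$ is optimal, and $M(X_0)=M(X)$ by (\ref{legendre}). Lemma \ref{crit} and (\ref{weighted}), applied on $X_0$, show that $(X_0,\xi)$ is $(A(v)+b)$-semistable.

\

Conversely, let $v$ be special and let $(X_0,\xi)$ be $(A(v)+b)$-semistable. We check $(\star)$ on $X$. Testing semistability on the constant filtrations $\pm1$ and on $\chi_{\pm\xi}$ gives the two equalities.

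Let $\chi$ be a filtration of $R$. The initial spaces, for $v$, of the subspaces $\{\chi\geq t\}$ define a $\T$-invariant filtration $\bar\chi$ of $\gr_vR$. A basis orthogonal for $v$ and $\chi$ induces a basis orthogonal for $v_0$ and $\bar\chi$, with the same values. So semistability and (\ref{weighted}) give $\LL(\bar\chi)\geq\int wG_\chi\,dx$.

Now fix $m$, and present $R$ as in the lemma. A rational cocharacter of $\T$ close to $\xi$ gives the same initial ideal, and the same ordering of the monomials of degree $m$. A multiple of it defines a special test configuration with central fibre $X_0$, in which each linear system in $R_m$ degenerates to its initial space. The log canonical threshold is lower semicontinuous, so
$$\lct(X;I^t_m(\chi))\geq\lct(X_0;I^t_m(\bar\chi))$$
for all $t$. Hence $\LL(\chi)\geq\LL(\bar\chi)$, and $(\star)$ holds. By Lemma \ref{crit}, $(v,b)$ is the optimal pair.
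\end{proof}

We end with the case $p=2$, where $W(x)=(1-x)_+$. Put $c=1-b$. The equalities in $(\star)$ read
\begin{equation}\label{moments}
\int(c-x)_+\,d\nu_v=1,\qquad\int x\,(c-x)_+\,d\nu_v=A(v).
\end{equation}

\begin{corollary}\label{ltwo}
Let $p=2$ and let $X$ be K-unstable.
\begin{enumerate}
\item The optimal destabilizing vector of mean $0$ and norm $1$ is, up to equivalence,
$$\frac{\min(v,c)-c+1}{\sqrt{c-A(v)-1}},\qquad\text{and}\qquad M(X)=-\sqrt{c-A(v)-1}.$$
\item The number $M(X)$ is algebraic.
\item If $c\geq T(v)$, then $v$ is divisorial, and $M(X)$ is reached by a special test configuration. This test configuration also minimizes the Donaldson--Futaki invariant divided by the $L^2$ norm.
\end{enumerate}
\end{corollary}

\begin{proof}
The measure of $\chi_{op}$ is the law of $1-w$, and $\int w^2dx=c-A(v)$ by (\ref{moments}). So $\chi_{op}$ has mean $0$, and its squared norm is $c-A(v)-1=-2q(v,b)$. With (\ref{legendre}), this gives (1).

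Let $\mu$ be the Duistermaat--Heckman measure of $\T$ on $X_0$. It has a piecewise polynomial density with rational coefficients, on a rational subdivision of a polytope of full dimension \cite{BP}. By Theorem \ref{hn}, the function
$$(\zeta,t)\longmapsto Q^\flat(\chi_\zeta+t)=t-\frac12+\frac12\int(1-t-\langle x,\zeta\rangle)_+^2\,d\mu(x)$$
reaches its minimum $Q_X$ at $(\xi,a)$, where $a=A(v)+b$. This function is piecewise rational, with pieces and coefficients defined over $\Q$. By the Tarski--Seidenberg theorem its minimum is algebraic, which gives (2).

If $c\geq T(v)$, then $1-a-\langle x,\xi\rangle\geq0$ on the polytope. The critical point equations become
$$\int(1-a-\langle x,\xi\rangle)\,d\mu=1,\qquad\int x\,(1-a-\langle x,\xi\rangle)\,d\mu=0 .$$
This is an invertible linear system with rational coefficients. So $\xi$ is rational, and $v$ is a multiple of a divisorial valuation defining a special test configuration. The Donaldson--Futaki invariant equals $\DD$ on it, and is at least $\DD$ on all the others.
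\end{proof}

For a smooth $X$ of volume $V$, Hisamoto and Xia \cite{His}, \cite{Xia} proved that
$$\inf_{\omega\in c_1(X)}\frac1V\int_X(1-e^{h_\omega})^2\,\omega^n=\min(M(X),0)^2,$$
where the Ricci potential is normalized by $\int_Xe^{h_\omega}\omega^n=V$. So the infimum of the Ricci--Calabi energy is always algebraic, and it equals $c-A(v)-1$ in the unstable case.

The following example, a case of the toric theory of \cite{Yao}, shows that Theorem \ref{main} cannot be improved to give a test configuration.

\begin{example}
Let $X=\mathbb P(\mathcal O\oplus\mathcal O(2))$ over $\mathbb P^2$, and let $F$ be the section with normal bundle $\mathcal O(-2)$. The measure of $\ord_F$ is $\frac3{62}(1+2x)^2dx$ on $[0,2]$. Its mean is $43/31>1$, so $X$ is K-unstable.

The optimal valuation $v$ is invariant under $GL_3$. It is therefore toric and fixed by the permutation matrices, so it is a multiple of the order of vanishing along one of the two invariant sections. Since $\Psi(x)\geq-x$, we have $A(v)-S(v)\leq q(v,b)<0$. This excludes the other section, for which $S=19/31$. Hence $v=k\,\ord_F$ with $k>0$.

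Put $c=k\tau$. Then (\ref{moments}) gives $\int_0^2(\tau-x)_+(x-1)(1+2x)^2dx=0$. This integral is positive for $\tau\geq2$, and equals $\tau^2(2\tau^3-5\tau-5)/10$ for $0<\tau\leq2$. So $\tau\approx1.946$ is the positive root of the irreducible cubic $2\tau^3-5\tau-5$, and the truncation is active. The first equation in (\ref{moments}) gives $k=124/(8\tau^2+15\tau+10)$. Hence
$$M(X)^2=\frac{124(\tau-1)}{8\tau^2+15\tau+10}-1 ,$$
which is irrational because $\tau$ has degree $3$. For a test configuration, $\DD$ and the squared norm are rational \cite{BHJ}. So no test configuration of $X$ is optimal.
\end{example}

\end{document}
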